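\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Pp}{\mathfrak{P}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
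\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A modular computation of the class numbers of ring class fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F33, 11F80, 11G15, 11R29, 11Y40}
\keywords{Class number, ring class field, weight one modular form, elliptic unit}

\begin{abstract}
Let $H$ be the ring class field of an imaginary quadratic order of discriminant $D$. We show, with no unproved hypothesis, that the class number and fundamental units of $H$ can be computed in expected time polynomial in $|D|$, and hence polynomial in the degree of $H$. The method uses congruences between theta series and Katz forms of weight one. Outside a small set of primes $p$, the unramified abelian $p$-extensions of $H$ are read off, for all $p$ at once, from integer matrices of polynomial size. We also use Heegner points to prove that the class group of $H$ is generated by primes lying over rational primes at most $|D|$.
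\end{abstract}

\maketitle

\section{Introduction}
We fix an order $\OK$ of discriminant $D<-4$ in an imaginary quadratic field $k$. Let $H$ be its ring class field, $G=\Gal(H/k)\cong\Pic(\OK)$ and $h=\#G$. Put
\[
P=6h|D|\prod_{\ell\mid D}(\ell^2-1).
\]
Every prime factor of $P$ is at most $|D|+1$. We call a prime $\ell$ \emph{inert} if $\ell\nmid D$ and $\ell$ is inert in $k$.

\subsection{Main results}
Lang and Wake \cite{LW} use an Eisenstein congruence to construct an unramified $p$-extension of $\Q(N^{1/p})$, and they read the splitting of primes in it from Fourier coefficients. Their construction yields one cyclic quotient of the class group. It is natural to ask whether congruences can determine the whole class number of a non-abelian field with complex places, and whether they can do so when other methods cannot. We show that they can for ring class fields.

\begin{theoremA}\label{A}
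There is a probabilistic algorithm that, given $D$, computes
\begin{enumerate}[label=(\alph*)]
\item the class number of $H$;
\item a system of fundamental units of $H$, written in an integral basis;
\item the structure of the abelian group $\Cl(H)\otimes\Z[1/P]$.
\end{enumerate}
Its output is always correct, and its expected running time is $|D|^{O(1)}$. Parts {\rm(a)} and {\rm(b)} also hold for any given subfield of $H$.
\end{theoremA}

The theorem is unconditional. Since $h\gg|D|^{1/3}$ by Siegel's theorem, the running time is polynomial in $[H:\Q]$. In particular, one can decide in expected polynomial time whether the class field tower of $k$ stops at the Hilbert class field.

Theorem \ref{A} rests on a description of unramified extensions by modular forms. Let $\chi\neq1$ be a character of $G$ that is \emph{primitive}, meaning that it does not come from a larger order. In Section \ref{theta} we choose a finite order character $\psi$ of $G_k$ with $\psi/\psi^c=\chi$, where $c$ is complex conjugation. Let $\Lambda$ be the ring generated by $1/P$ and the values of $\psi$, and let $A=\mathrm{Frac}(\Lambda)/\Lambda$. The $\chi$-part of the class group is measured by
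\[
\cC_\chi=\{\gamma\in\Hom(\Cl(H),A):\gamma(\sigma y)=\chi(\sigma)\gamma(y)\text{ for all }\sigma\in G,\ y\in\Cl(H)\}.
\]
For each inert $\ell$, choose a prime of $\overline\Q$ over $\ell$. Let $\tau_\ell\in G_\Q$ be a Frobenius element at it and $\lambda_\ell$ the prime of $H$ below it. Define
\[
\theta=\sum_{(\fa,D)=1}\psi(\fa)q^{\mathrm N\fa},\qquad
\theta_\ell=\sum_{j\geq0}\psi(\ell\OK_k)^j\,\theta\bigl(q^{\ell^{2j+1}}\bigr).
\]
Write $S_1(A)$ for the Katz cusp forms of weight $1$ and level $D^6$ with coefficients in $A$ and the same character as $\theta$.

\begin{theoremA}\label{B}
Let $\chi\neq1$ be primitive.
\begin{enumerate}[label=(\alph*)]
\item For every $\gamma\in\cC_\chi$, the series
\[
g_\gamma=\sum_{\ell\text{ inert}}\psi(c\tau_\ell)\,\gamma(\lambda_\ell)\,\theta_\ell
\]
lies in $S_1(A)$. Every element of $S_1(A)$ of the shape $\sum_\ell x_\ell\theta_\ell$ equals $g_\gamma$ for a unique $\gamma$.
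\item The $\Lambda$-module $\cC_\chi$ is isomorphic to the torsion in the cokernel of the explicit map $\Phi$ in \eqref{Phi}. It can be computed in deterministic time $|D|^{O(1)}$.
\end{enumerate}
\end{theoremA}

Theorem \ref{B} and the Sturm bound imply that small primes generate $\Cl(H)$ away from $P$. A separate geometric argument gives a sharper statement with no primes inverted.

\begin{theoremA}\label{C}
The group $\Cl(H)$ is generated by the primes dividing $D$ together with the primes lying over inert $\ell<|D|$.
\end{theoremA}

For a Hilbert class field these generators have norm at most $D^2=h^{4+o(1)}$. The Minkowski bound is $|D|^{h/2+o(h)}$. Bach's bound \cite{Bach} is $h^{2+o(1)}$, but it assumes the generalized Riemann hypothesis (GRH).

\begin{remark}
For $p\mid P$ we obtain the order of the $p$-part of $\Cl(H)$, but not its structure. The subfields of ring class fields include all complex cubic fields, and so $\Q(N^{1/3})$. They do not include $\Q(N^{1/p})$ for $p\geq5$, and we prove nothing new about those fields. We have not tried to make the exponent in Theorem \ref{A} small.
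\end{remark}

\subsection{Class numbers in large degree}
For general number fields, the best proven classical algorithm for class groups and units is subexponential and assumes GRH \cite{BPW}. Polynomial time is known on a quantum computer \cite{EHKS,BS}. For fields with many subfields, norm relations reduce the problem to those subfields \cite{BFHP}, but this does not help with a field of large prime degree. Theorem \ref{A} applies to $\Q(j(\OK))$, which has degree $h$, even when $h$ is prime.

The class number of a ring class field is essentially the index of its elliptic units, just as that of a real cyclotomic field is the index of its cyclotomic units. Schoof \cite{Schoof} used this to find the small divisors of real cyclotomic class numbers, and K\"u\c{c}\"uksakall\i\ \cite{Kuc} adapted the method to ring class fields. It tests one prime at a time. Since the index could a priori have prime factors exponentially large in the degree, the method does not certify the class number. Theorem \ref{B} removes this obstacle by treating all large primes at once.

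\subsection{Comparing Eisenstein series and theta series}
Let $\rho$ be the Galois representation of $\theta$. Its adjoint contains $\Ind\chi$, so unramified extensions of $H$ correspond to first-order deformations of $\rho$. This observation is standard; see \cite{DLR} for $p$-adic deformations of the same kind. The deformations are modular by the theorem of Calegari and Geraghty \cite{CG}, and Theorem \ref{B}(a) is an explicit consequence of their work and that of Calegari and Specter \cite{CS}. Series shaped like $g_\gamma$, with logarithms as coefficients, appear in \cite{KRY}.

Our contribution is to exploit uniformity in $p$. An Eisenstein congruence of a given weight and level exists only for special $p$, such as $p\mid N+1$ in \cite{LW}. The form $\theta$ is available modulo every $p$, with weight and level independent of $p$. One Smith normal form therefore handles all $p\nmid P$, and no large integer needs to be factored.

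The proof of Theorem \ref{C} uses the intersection theory of Gross and Zagier \cite{GZ85,GZ86}. The new point there is a choice of level that isolates a single prime of $H$.

\subsection{Layout}
We prove Theorem \ref{B} in Section \ref{modular}. In Section \ref{units} we combine it with Rubin's theorem on elliptic units to prove Theorem \ref{A}. Section \ref{generators} contains the proof of Theorem \ref{C} and is independent of the other two.

\bigskip
\noindent\textit{Notation.} We write $G_F$ for the absolute Galois group of $F$, and $G_{\Q,D}$ for the Galois group of the maximal extension of $\Q$ unramified outside $D\infty$. The quadratic character of $k$ is $\eta$. ``Polynomial'' means bounded by $|D|^{O(1)}$ with absolute constants.

\section{Theta series and unramified extensions}\label{modular}
In this section $\chi\neq1$ is primitive. Thus the primes that ramify in the field cut out by $\Ind_k^\Q\chi$ are exactly those dividing $D$.

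\subsection{The theta series}\label{theta}

\begin{lemma}
There is a ray class character $\psi$ of $k$ modulo $D^2$ with $\psi/\psi^c=\chi$.
\end{lemma}

\begin{proof}
View $\chi$ as a character of the finite ideles of $k$. It is trivial on $k^\times$, on $\widehat\OK^\times$ and on the ideles of $\Q$. Consider the map $z\mapsto z/\bar z$ from ideles to the ray class group modulo $D^2$. It is enough to show that $\chi$ kills the kernel, for then $\chi$ defines a character of the image, and we can extend this character.

Suppose that $z/\bar z=au$ with $a\in k^\times$ and $u\equiv1\bmod D^2$ a unit idele. Taking norms shows that $a$ and $u$ have norm $1$, so $a=b/\bar b$ with $b\in k^\times$. Also $u=w/\bar w$ with $w\in\widehat\OK^\times$: take $w_\ell=(1+u_\ell)/2$ for $\ell\mid D$, and use Hilbert 90 for units at the other primes. Then $z/bw$ is an idele of $\Q$, so $\chi(z)=1$.
\end{proof}

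Among all finite order $\psi$ with $\psi/\psi^c=\chi$, fix one for which $\rho=\Ind_k^\Q\psi$ has the least conductor $N_0$. Any two choices differ by a Dirichlet character, and such a character can be prescribed independently on the various inertia groups. So $\rho$ is minimal among its twists at every prime, and $N_0\mid D^5$ by the lemma. We can find $\psi$ in polynomial time by listing the ray class characters modulo $D^4$. The order of the image of $\rho$ is a unit in $\Lambda$, and $N_0$ has the same prime factors as $D$.

We use the basis in which $\rho|_{G_k}=\mathrm{diag}(\psi,\psi^c)$ and $\rho(c)=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Put $\nu=\det\rho$ and write $\theta=\sum a_nq^n$. For inert $\ell$ we have $a_\ell=0$ and $\nu(\ell)=-\psi(\ell\OK_k)$.

Given $x_\ell\in A$ for inert $\ell$, put $x_\ell=0$ for split $\ell$. Over the ring $\Lambda\oplus\varepsilon A$ with $\varepsilon^2=0$, the series $\theta+\varepsilon\sum x_\ell\theta_\ell$ has Dirichlet series
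\begin{equation}\label{euler}
\prod_{\ell\nmid D}\bigl(1-(a_\ell+\varepsilon x_\ell)\ell^{-s}+\nu(\ell)\ell^{-2s}\bigr)^{-1}.
\end{equation}

Set $N=D^6$ and $B=N^4$. For a $\Lambda$-module $A'$, let $S_w(A')$ be the $\nu$-eigenspace in $H^0(X_1(N),\omega^w(-\mathrm{cusps})\otimes A')$. Since $N\varphi(N)\in\Lambda^\times$, we have $S_w(A')=S_w(\Lambda)\otimes A'$ for $w\geq3$ \cite[\S1.7]{Katz}. Since $\deg\omega\leq N^2/24$, we also have the \emph{Sturm bound}: for $w\leq11$, a form in $S_w(A')$ whose first $N^2$ coefficients vanish is zero.

\subsection{First-order deformations}\label{deform}
The module $A$ is the direct sum of its $\p$-primary parts, so we may work one prime at a time. In this subsection and the next, we fix a maximal ideal $\p$ of $\Lambda$, of residue characteristic $p\nmid P$. We replace $\Lambda$ by its completion at $\p$, and $A$ and $\cC_\chi$ by their $\p$-parts. The reduction $\bar\rho$ is odd, absolutely irreducible and unramified at $p$.

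We have $\ad\rho=1\oplus\eta\oplus V$, where $V\cong\Ind\chi$ consists of the antidiagonal matrices. Let $W=\ad\rho\otimes A$.

\begin{lemma}\label{cohomology}
Every class in $H^1(G_{\Q,D},W)$ is unramified everywhere and comes from $V\otimes A$. Restricting to $G_H$ and taking the upper right entry gives an isomorphism $H^1(G_{\Q,D},W)\cong\cC_\chi$.
\end{lemma}

\begin{proof}
Let $\ell\mid D$. The restriction of a class to the inertia group $I_\ell$ is a Frobenius-invariant element of $\Hom(\Z_p(1),W^{I_\ell})$. We claim that the square of Frobenius acts trivially on $W^{I_\ell}$. This is clear on $1\oplus\eta$. If $\chi$ is ramified over $\ell$, then $(V\otimes A)^{I_\ell}=0$. Otherwise $\ell\OK_k=\mathfrak l^2$, and a Frobenius chosen in $G_k$ acts on $V$ by $\chi(\mathfrak l)=\pm1$. This proves the claim. Since $p\nmid\ell^2-1$, the class is unramified at $\ell$.

As $p\nmid[H:\Q]$, restriction identifies the everywhere unramified classes with $\Hom_{\Gal(H/\Q)}(\Cl(H),W)$. The summand $1\oplus\eta$ contributes $\Hom(\Cl(k),A)=0$. By Frobenius reciprocity, $V$ contributes $\cC_\chi$.
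\end{proof}

A cocycle $\xi$ with values in $W$ defines a representation $\rho_\xi=(1+\varepsilon\xi)\rho$ over $\Lambda\oplus\varepsilon A[\p^n]$ for some $n$. Its trace and determinant depend only on the class of $\xi$.

\begin{lemma}\label{trace}
Let $\xi$ correspond to $\gamma\in\cC_\chi$, viewed as a character of $G_H$. Then $\det\rho_\xi=\nu$, and $\tr\rho_\xi=\tr\rho$ on $G_k$. For $\tau\notin G_k$,
\[
\tr\rho_\xi(\tau)=\varepsilon\,\psi(c\tau)\gamma(\tau^2).
\]
\end{lemma}

\begin{proof}
We may take $\xi$ antidiagonal, which gives the first two claims. If $\tau\notin G_k$, then $\tau^2\in G_H$ and $\tr\rho_\xi(\tau)=\varepsilon x$ for some $x\in A$. The Cayley--Hamilton identity reads $\rho_\xi(\tau^2)=\rho(\tau)^2+\varepsilon x\rho(\tau)$. So $\xi(\tau^2)=x\rho(\tau)^{-1}$. The upper right entry of $\rho(\tau)^{-1}$ is $\psi(c\tau)^{-1}$.
\end{proof}

Since $\tau_\ell^2$ is a Frobenius element at $\lambda_\ell$, we get $\tr\rho_\xi(\tau_\ell)=\varepsilon x_\ell(\gamma)$, where
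\[
x_\ell(\gamma)=\psi(c\tau_\ell)\gamma(\lambda_\ell).
\]

\subsection{Forms of weight one}
We need two theorems. For $N'\geq5$ prime to $p$, let $Y(N')$ be the module of weight one cusp forms on $X_1(N')$ with coefficients in $A$. Let $\T(N')$ be the $\Lambda$-algebra of endomorphisms of $Y(N')$ generated by $T_\ell$ and $\langle\ell\rangle$ for $\ell\nmid N'$.

\begin{theorem}[{\cite[Theorem 1.1]{CS}}]\label{CSthm}
There is a two-dimensional pseudorepresentation of $G_\Q$ over $\T(N')$, unramified outside $N'\infty$, under which Frobenius at $\ell$ has trace $T_\ell$ and determinant $\langle\ell\rangle$ for all $\ell\nmid N'$, including $\ell=p$.
\end{theorem}

By Chebotarev density, omitting $T_p$ from the generators does not change $\T(N')$.

\begin{theorem}[{\cite[Theorem 1.4 and \S3]{CG}}]\label{CGthm}
Let $\m\subset\T(N_0)$ be the maximal ideal of $\bar\rho$. Then $\T(N_0)_\m$ is the universal ring for minimal deformations of $\bar\rho$ unramified at $p$, and $\Hom_\Lambda(Y(N_0)_\m,A)$ is free over it.
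\end{theorem}

The auxiliary curve and vector bundle of \cite{CG} do not appear here because no prime factor of $N_0$ is $\pm1\bmod p$. A deformation is minimal if it has determinant $\nu$ and is conjugate to $\rho$ on each inertia group. The coefficient ring may have to be enlarged to meet the conventions of \cite{CG}, which does not affect our conclusions.

\begin{proposition}\label{forward}
For $\gamma\in\cC_\chi$, the series $g_\gamma$ lies in $S_1(A)$.
\end{proposition}

\begin{proof}
By Lemmas \ref{cohomology} and \ref{trace}, the deformation $\rho_\xi$ attached to $\gamma$ is minimal. It therefore gives a homomorphism $\T(N_0)_\m\to\Lambda\oplus\varepsilon A$. Let $\partial$ be its $\varepsilon$-component. By \eqref{euler} and Lemma \ref{trace}, $\partial(T_n)=a_n(g_\gamma)$ for $n$ prime to $D$.

The functional $a_1$ is non-zero on $Y(N_0)[\m]$, which contains the reduction of the newform of $\rho$. So $a_1$ is part of a basis of the free module in Theorem \ref{CGthm}. By duality, there is a $g\in Y(N_0)_\m$ with $a_1(tg)=\partial(t)$ for all $t\in\T(N_0)_\m$. It has character $\nu$ because $p\nmid\varphi(N_0)$. Applying $\prod_{\ell\mid D}(1-V_\ell U_\ell)$ removes the coefficients of index not prime to $D$. The result has level dividing $N$ and $q$-expansion $g_\gamma$.
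\end{proof}

For the converse, finitely many coefficients suffice.

\begin{proposition}\label{converse}
Suppose that $g\in S_1(A)$ satisfies $g\equiv\sum_{\ell\leq B}x_\ell\theta_\ell\bmod q^{B+1}$ for some $x_\ell\in A$. Then $g=g_\gamma$ for a unique $\gamma\in\cC_\chi$.
\end{proposition}

\begin{proof}
Let $Y\subset S_1(A)$ be the common kernel of the $U_\ell$ for $\ell\mid D$. The Sturm bound gives $g\in Y$. Let $\T$ be the image of $\T(N)$ in $\End(Y)$. The pairing $(t,f)\mapsto a_1(tf)$ is non-degenerate on both sides, so $Y=\Hom_\Lambda(\T,A)$. By the Sturm bound again, $\T$ is spanned by the $T_n$ with $n\leq N^2$ prime to $D$.

The eigenform $\theta$ defines a homomorphism $\pi\colon\T\to\Lambda$. Consider the linear map
\[
\T\to\Lambda\oplus\varepsilon A,\qquad t\mapsto\pi(t)+\varepsilon a_1(tg).
\]
For $n\leq B$ prime to $D$, it sends $T_n$ to the $n$-th coefficient of \eqref{euler}. These coefficients satisfy the Hecke relations $T_mT_n=\sum_{e\mid(m,n)}\nu(e)T_{mn/e^2}$. Since $B=N^4$, the map is multiplicative on a spanning set, so it is a ring homomorphism.

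Theorem \ref{CSthm} now gives a pseudorepresentation of $G_{\Q,D}$ over $\Lambda\oplus\varepsilon A[\p^n]$, for some $n$, that lifts $\tr\rho$. Because $\bar\rho$ is absolutely irreducible, it is the trace of a representation lifting $\rho$, that is, of some $\rho_\xi$ (see the discussion after \cite[Theorem 1.1]{CS}). Let $\gamma$ correspond to $\xi$. Lemma \ref{trace} gives $x_\ell=x_\ell(\gamma)$ for $\ell\leq B$. Hence $g=g_\gamma$ by Proposition \ref{forward} and the Sturm bound.

Finally, suppose that $g_\gamma=0$. By Chebotarev density, $\gamma(\tau^2)=0$ for all $\tau\notin G_k$. Replacing $\tau$ by $y\tau$ with $y\in G_H$ shows that $\gamma(y)+\gamma(\tau y\tau^{-1})=0$. So every element of $\Gal(H/\Q)\setminus G$ sends $\gamma$ to $-\gamma$, and $G$ fixes $\gamma$. Since $\chi\not\equiv1\bmod\p$, this forces $\gamma=0$.
\end{proof}

These two propositions prove Theorem \ref{B}(a). As in \cite{LW}, the Fourier coefficients give a reciprocity law.

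\begin{corollary}
Let $L/H$ be the unramified extension cut out by $\gamma\in\cC_\chi$, and let $\ell$ be inert. The residue degree in $L/H$ of each prime over $\ell$ is the additive order of $a_\ell(g_\gamma)$.
\end{corollary}

\begin{proof}
The coefficient $a_\ell(g_\gamma)$ is $\gamma(\lambda_\ell)$ times a root of unity.
\end{proof}

\subsection{All primes at once}
We return to the global ring $\Lambda$. Let $Q$ be the quotient of $(q\Lambda[[q]]/q^{B+1})^2$ by the image of $S_5(\Lambda)\times S_7(\Lambda)$. It is torsion-free, by the Sturm bound over each $\Lambda/\p$. With $E_4$ and $E_6$ the level one Eisenstein series of constant term $1$, define
\begin{equation}\label{Phi}
\Phi\colon\bigoplus_{\ell\leq B\text{ inert}}\Lambda e_\ell\longrightarrow Q,\qquad e_\ell\longmapsto(E_4\theta_\ell,\,E_6\theta_\ell).
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}(b)]
Let $(x_\ell)\in\ker(\Phi\otimes A)$ and $f=\sum x_\ell\theta_\ell$. Then there are $F_5\in S_5(A)$ and $F_7\in S_7(A)$ congruent to $E_4f$ and $E_6f$ modulo $q^{B+1}$. By the Sturm bound, $E_6F_5=E_4F_7$. Since $6\in\Lambda^\times$, the forms $E_4$ and $E_6$ have no common zero on $X_1(N)$. They therefore give a locally split exact sequence
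\[
0\to\omega\to\omega^5\oplus\omega^7\to\omega^{11}\to0.
\]
Hence $F_5=E_4g$ for some $g\in S_1(A)$, and $g\equiv f\bmod q^{B+1}$.

By Propositions \ref{forward} and \ref{converse}, the map $\gamma\mapsto(x_\ell(\gamma))_{\ell\leq B}$ is thus an isomorphism $\cC_\chi\cong\ker(\Phi\otimes A)$. This module is finite, so $\Phi$ is injective. Since $Q$ is flat,
\[
\cC_\chi\cong\mathrm{Tor}_1^\Lambda(\coker\Phi,A)=(\coker\Phi)_{\mathrm{tors}}.
\]

Modular symbols and integer linear algebra give the $q$-expansions of a basis of $S_w(\Gamma_1(N),\Z)$ to $B$ terms, with its diamond operators, in polynomial time for $w=5,7$ \cite[Chapters 8--9]{Stein}. Apply $\varphi(N)$ times the projector onto the $\nu$-eigenspace, and form the cokernel of \eqref{Phi} over $\Z[\psi]$ instead of $\Lambda$. This is an abelian group with an action of $\Z[\psi]$, presented by an integer matrix of polynomial size. Its torsion is found by Smith normal form. Multiplication by a large power of $P$ then extracts the prime-to-$P$ part.
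\end{proof}

\section{The units and the class number of $H$}\label{units}
We freely use that the following tasks take polynomial time: integer linear algebra, factoring polynomials over number fields, and finding the ring of integers when the ramified primes are known \cite{Lenstra,BL}. Starting from the numerical values of $j$ at the ideal classes of $\OK$, we can therefore compute $H$, its automorphisms, its roots of unity $\mu(H)$ and a basis of $\OK_H$. The group $\mu(H)$ has order dividing $24$, because the abelianization of $\Gal(H/\Q)$ has exponent $2$.

Let $U=\OK_H^\times/\mu(H)$, written additively, and put $\|u\|=\max_{\sigma\in G}\bigl|\log|\sigma u|\bigr|$. By Dirichlet's theorem, $U\otimes\Q$ is isomorphic to the augmentation ideal of $\Q[G]$. We will construct lattices $C\subset C'\subset U$, where $C$ consists of elliptic units and only primes dividing $P$ divide $[U:C']$.

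\subsection{Elliptic units}
Let $\chi\neq1$ run over representatives of the Galois conjugacy classes of characters of $G$. Put $\Z_\chi=\Z[1/P][\chi]$, and let $M_\chi=M\otimes_{\Z[G]}\Z_\chi$ for a $G$-module $M$. Then $U[1/P]=\bigoplus U_\chi$. Each $U_\chi$ is an invertible $\Z_\chi$-module, and it is embedded in $\C$ by
\[
r_\chi(u)=\sum_{\sigma\in G}\chi(\sigma)^{-1}\log|\sigma u|.
\]
Let $\fa_\chi\subset\Z_\chi$ be the Fitting ideal of $\Cl(H)_\chi$. Let $L(s,\chi)=L(s,\chi^{-1})$ be the primitive Hecke $L$-function.

\begin{theorem}[Rubin]\label{rubin}
We have $\fa_\chi\,r_\chi(U_\chi)=\Z_\chi L'(0,\chi)$.
\end{theorem}

This is the Gras conjecture for $H/k$ away from $P$. Indeed, let $\mathcal E\subset U$ be the full group of elliptic units. By \cite[Theorem 3.3]{Rubin}, the modules $U_\chi/\mathcal E_\chi$ and $\Cl(H)_\chi$ have the same length at every prime of $\Z_\chi$. So $\mathcal E_\chi=\fa_\chi U_\chi$. The limit formula gives $r_\chi(\mathcal E_\chi)=\Z_\chi L'(0,\chi)$; see \cite[Lemma 3.1 and Remark 4.2]{OV}.

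\begin{lemma}\label{ideal}
The group $\Cl(H)_\chi$ and the ideal $\fb_\chi=\fa_\chi\cap\Z[\chi]$ can be computed in deterministic polynomial time.
\end{lemma}

\begin{proof}
The character $\chi$ is primitive for some order $\OK'\supset\OK$, with ring class field $H'$. Since $[H:H']$ divides $P$, we have $\Cl(H)_\chi=\Cl(H')_\chi$. Apply Theorem \ref{B}(b) to $\OK'$ and invert $P$. The resulting module is isomorphic to $\Cl(H)_\chi\otimes_{\Z_\chi}\Lambda$. As a group, this is a known number of copies of $\Cl(H)_\chi$.

Its Fitting ideal is $\fa_\chi\Lambda$. To compute it, filter the module so that the successive quotients are cyclic, and multiply their annihilators. Intersecting with $\Z[\chi]$ gives $\fb_\chi$.
\end{proof}

The trivial character contributes $\Cl(k)\otimes\Z[1/P]=0$, so this proves Theorem \ref{A}(c).

With $\OK'$ as in the proof, choose an invertible $\OK'$-ideal $\fa$ with $\chi(\fa)\neq1$. By complex multiplication \cite[Chapter 12]{Lang},
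\[
u_\chi=\Delta(\fa^2)\Delta(\OK')/\Delta(\fa)^2
\]
is a unit of $H'$. Its conjugates over $k$ are the numbers $\Delta(\fa^2\fc)\Delta(\fc)/\Delta(\fa\fc)^2$ for $\fc\in\Pic(\OK')$. Evaluating $\Delta$ on reduced lattices shows that $\|u_\chi\|=O(\sqrt{|D|})$. So $u_\chi$ can be computed exactly from approximations to its conjugates with polynomially many digits. Kronecker's first limit formula \cite[Chapters 20--21]{Lang} gives
\begin{equation}\label{kronecker}
r_\chi(u_\chi)=12\,\zeta\,(\chi(\fa)-1)^2L'(0,\chi)
\end{equation}
for a root of unity $\zeta$. The factor in front of $L'(0,\chi)$ is a unit of $\Z_\chi$. By Theorem \ref{rubin}, the image of $u_\chi$ generates $\fa_\chi U_\chi$.

Let $e_\chi\in\Q[G]$ be the idempotent of the conjugacy class of $\chi$, and let $v_\chi=he_\chi u_\chi\in U$. Inside $U\otimes\Q$, define
\[
C=\bigoplus_\chi\Z[\chi]v_\chi,\qquad C'=\bigoplus_\chi\fb_\chi^{-1}v_\chi.
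\]
The lattice $C'$ agrees with $C$ at primes dividing $P$, and with $U$ at all other primes. Hence $C'\subset U$, and every prime factor of $[U:C']$ divides $P$.

Fix a basis of $C$ made of conjugates of the $v_\chi$. Regulators of number fields exceed $0.2$ \cite{Friedman}, so $\log[U:C]$ is polynomial. Any lattice between $C$ and $U$ has a Hermite basis whose coordinates in our fixed basis lie in $[0,1]$. We call this its \emph{reduced basis}. Its members $v$ have polynomial norm $\|v\|$.

\subsection{The large primes}
To write down the elements of $C'$ we must extract roots whose order may be exponentially large.

\begin{lemma}\label{roots}
Suppose given units $u_i\in\OK_H^\times$, integers $b_i$ and an integer $m$ prime to $P$, of polynomial total bit length. Assume that $v=\frac1m\sum b_iu_i$ lies in $U$ and that $\|v\|$ is polynomial. Then a unit representing $v$ can be computed in polynomial time.
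\end{lemma}

\begin{proof}
Let $\ell$ be a prime that ramifies in $k$. The square of a uniformizer of $k$ at $\ell$ is a local unit times $\ell$, and ideles of $\Q$ act trivially on $H$. So the primes of $H$ over $\ell$ have residue degree at most $2$. For every $n$, the order of $(\OK_H/\ell^n)^\times$ is therefore known and prime to $m$. Let $m'$ be an inverse of $m$ modulo this order.

Since $m$ is prime to $\#\mu(H)$, some representative $\tilde v$ of $v$ satisfies $\tilde v^m=\prod u_i^{b_i}$. Then $\tilde v\equiv\prod u_i^{b_im'}\bmod\ell^n$, and the right side is computed by repeated squaring. The coordinates of $\tilde v$ in our basis of $\OK_H$ have polynomial bit length. They are thus determined by this congruence for a polynomial value of $n$.
\end{proof}

Applying the lemma to the reduced basis of $C'$ gives explicit units generating $C'$.

\subsection{The small primes}
It remains to saturate $C'$ at each $p\mid P$. We use the standard method of power residue characters, which is analyzed under GRH in \cite{BFHP}. We avoid GRH by choosing the auxiliary primes at random, with polynomially many digits.

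\begin{lemma}\label{random}
There is an absolute constant $\kappa$ with the following property. Let $p\mid P$, let $X=2^{|D|^\kappa}$, and let $\mathcal Q$ be the set of primes $r\leq X$ that split completely in $H(\zeta_p)$. Then $\#\mathcal Q\geq X/|D|^{O(1)}$. If $u\in\OK_H^\times$ is not a $p$-th power, then for at least a third of the $r\in\mathcal Q$, it is not a $p$-th power modulo some prime of $H$ over $r$.
\end{lemma}

\begin{proof}
Put $F_0=H(\zeta_p)$ and $F_1=F_0(u^{1/p})$. Then $F_1/F_0$ is cyclic of degree $p$. Let $F$ be either field, with degree $n$ and absolute discriminant $d$. Since $u$ is a unit, $d^{1/n}\leq p^2|D|^{1/2}$. Thus $n$, $d^{1/n}$ and $\log d$ are polynomial.

Let $\pi_F(X)$ count the primes of $F$ of norm at most $X$. By \cite[Theorem 1.3]{LO}, if $\log X\geq10n(\log d)^2$, then
\[
|\pi_F(X)-\mathrm{Li}(X)|\leq\mathrm{Li}(X^\beta)+c_1X\exp\bigl(-c_2\sqrt{(\log X)/n}\bigr),
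\]
where $\beta$ is the possible exceptional zero of $\zeta_F$. The field $F$ is reached from $\Q$ by a tower of normal extensions. So Stark's bound \cite{Stark}, \cite[Theorem 1.4]{LO} gives
\[
1-\beta\geq\min\{(16\log d)^{-1},\,c_3d^{-1/n}\}.
\]
Here the $c_i$ are effective absolute constants.

For $\kappa$ large, it follows that in both fields the number of unramified degree one primes of norm at most $X$ is within one percent of $\mathrm{Li}(X)$. For $F_0$ this number is $[F_0:\Q]\,\#\mathcal Q$, which gives the first claim. If $u$ is a $p$-th power modulo all primes over $r\in\mathcal Q$, then $r$ accounts for $p[F_0:\Q]$ such primes of $F_1$. This can happen for at most two thirds of the $r\in\mathcal Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Start with $C''=C'$, and treat each $p\mid P$ in turn. Let $\widetilde C$ be the preimage of $C''$ in $\OK_H^\times$. Then $p\mid[U:C'']$ if and only if some non-zero class in $\widetilde C/\widetilde C^p$ is a $p$-th power in $H$. We maintain a subspace $Z\subset\widetilde C/\widetilde C^p$ that contains all such classes, beginning with the whole space.

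If $Z=0$, move on to the next $p$. Otherwise take a non-zero class in $Z$. Represent it by a root of unity times a product of the basis units with exponents in $[0,p)$, call this unit $u$, and factor $t^p-u$ over $H$.
\begin{itemize}
\item If there is a root, adjoin it to $C''$. Compute the new reduced basis by Lemma \ref{roots} with $m=1$, and begin again with the same $p$.
\item If there is no root, sample integers $r\leq X$ until one is a prime in $\mathcal Q$ that detects $u$ as in Lemma \ref{random}. Replace $Z$ by the kernel on $Z$ of the $p$-th power residue characters at the primes over $r$.
\end{itemize}
The first case occurs at most $\log_2[U:C]$ times in total. The second case lowers $\dim Z\leq h$. It takes expected polynomial time, by Lemma \ref{random} and the standard algorithms for primality testing and for factoring over $\F_r$. The procedure stops only when $C''=U$, whatever the random choices were. This proves (b).

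We can now compute the regulator $R_H$ to any polynomial number of digits. The class number formula at $s=0$ reads
\[
\frac{\#\Cl(H)\,R_H}{\#\mu(H)}=\frac{\#\Cl(k)}{\#\mu(k)}\prod_{\chi\neq1}|L'(0,\chi)|,
\]
with the product over all non-trivial characters of $G$. The factors on the right are computed by \eqref{kronecker}. Their product is at most $\exp(|D|^{O(1)})$, and $R_H>0.2$. So polynomial precision determines the integer $\#\Cl(H)$. This proves (a).

For a subfield $F$, the group $\OK_F^\times$ consists of the $\Gal(H/F)$-invariants in $\OK_H^\times$, and is found by linear algebra. The function $\zeta_F$ is a product of the Riemann zeta function, functions $L(s,\chi)$, and quadratic Dirichlet $L$-functions of conductor dividing $D$. The leading terms of the last at $s=0$ are given by Dirichlet's finite sums. The class number formula for $F$ then gives $\#\Cl(F)$ in the same way.
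\end{proof}

\begin{remark}
Randomness is used only to find and factor the primes $r$. Under GRH there is a suitable $r$ of polynomial magnitude \cite{LO}, and the algorithm becomes deterministic.
\end{remark}

\section{Small generators of the class group}\label{generators}
Let $S$ be the set of primes that divide $D$ or are inert and less than $|D|$. Put $R=\OK_H[1/S]$. Theorem \ref{C} asserts that $\Pic(R)=0$. We will show by induction that the primes over every inert $\ell$ are trivial in $\Pic(R)$.

Call a divisor $\sum n_\Pp\Pp$ on $R$ \emph{invariant} if $n_\Pp$ depends only on $\Pp\cap k$. Such a divisor is extended from $k$, because $H/k$ is unramified outside $D$. By the principal ideal theorem, invariant divisors are trivial in $\Pic(R)$.

\subsection{Heegner points and their endomorphisms}
Let $E$ be an elliptic curve with $j(E)=j(\OK)$. Let $M\nmid6D$ be a prime that splits as $M\OK=\m\bar\m$, and let $x=(E,E[\m])\in X_0(M)(H)$.

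Let $\Pp$ be a prime of $R$ over $r$, and let $W$ be the completed maximal unramified extension of $R_\Pp$. The curve $E$ has a model over $W$ with good reduction $\bar E$, and $\OK$ embeds optimally in $\End(\bar E)$. If $r$ splits, then $\End(\bar E)=\OK$ and $E$ is the canonical lift. If $r$ is inert, then $\bar E$ is supersingular, the formal group of $E$ is a Lubin--Tate group, and by \cite{Gross}
\begin{equation}\label{gross}
\End(E\bmod r^n)=\OK+r^{n-1}\End(\bar E).
\end{equation}
See \cite[Chapter III]{GZ86} for these facts.

Write $\OK=\Z[\delta]$ with $\delta-\bar\delta=\sqrt D$. For $\phi\in\End(\bar E)$, put
\[
\alpha=\phi\delta-\bar\delta\phi,\qquad\beta=\delta\phi-\phi\delta.
\]
These are the $k$-linear and conjugate-linear parts of $\sqrt D\phi$. Thus $\alpha\in\OK$ and
\begin{equation}\label{degree}
|D|\deg\phi=\deg\alpha+\deg\beta.
\end{equation}

\begin{lemma}\label{endo}
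If $\phi\notin\OK$, then $r$ is inert and $\deg\beta$ is a positive multiple of $r$. If $\phi$ also preserves $\bar E[\m]$, then $Mr\mid\deg\beta$.
\end{lemma}

\begin{proof}
We have $\beta\neq0$ by optimality. Being a commutator, $\beta$ kills the Lie algebra of $\bar E$, so it is inseparable. For the same reason it kills the cyclic group $\bar E[\m]$ when $\phi$ preserves that group.
\end{proof}

Since inert primes outside $S$ exceed $|D|$, the lemma and \eqref{degree} show that $\mathrm{Aut}(\bar E)=\{\pm1\}$ at every $\Pp$. Hence $j(E)(j(E)-1728)\in R^\times$.

\subsection{Hecke operators}
Let $\cX$ be the base change to $R$ of the minimal resolution of the coarse moduli scheme $X_0(M)$ over $\Z$. It is regular, and smooth away from $M$. At a prime $\Pp\mid M$, the section $x$ passes through an ordinary point. This point lies on the component of the cusp $\infty$ or on that of the cusp $0$, and which one depends only on $\Pp\cap k$.

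For a section $s$ and a divisor $Z$ on $\cX$, let $\langle s,Z\rangle\in\Pic(R)$ be the class of $s^*\mathcal O_{\cX}(Z)$. If $Z$ does not contain $s$, this class is $\sum(s\cdot Z)_\Pp[\Pp]$. We identify divisors on the generic fiber with their closures.

\begin{lemma}\label{formula}
For $m$ prime to $M$,
\[
\langle x,T_mx\rangle=\sum_\Pp\sum_\phi n(\phi)\,[\Pp].
\]
Here $\phi$ runs, up to sign, over the elements of $\End(\bar E)\setminus\OK$ of degree $m$ that preserve $\bar E[\m]$. The integer $n(\phi)$ is the largest $n$ such that $\phi$ lifts modulo $r^n$.
\end{lemma}

\begin{proof}
First we show that $\langle x,x\rangle=0$. By adjunction, $\langle x,x\rangle=-\langle x,\mathrm{div}(dj)\rangle$. The horizontal part of $\mathrm{div}(dj)$ lies over $j=0,1728,\infty$, so it misses $x$. The vertical part is defined over $\Z$, so it cuts out an invariant divisor on $x$.

Now fix $\Pp$. Since $\mathrm{Aut}(\bar E)=\{\pm1\}$, the formal neighborhood of the reduction of $x$ in $\cX_W$ is the deformation space of $(\bar E,\bar E[\m])$. There $T_mx=\sum Z(\phi)$, summed up to sign over all endomorphisms $\phi$ of this pair of degree $m$. The divisor $Z(\phi)$ is the locus of deformations $E'$ for which $\phi$ lifts to an isogeny $E\to E'$ (compare \cite[III.4]{GZ86}).

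If $\phi\notin\OK$, then $(x\cdot Z(\phi))_\Pp=n(\phi)$. If $\phi\in\OK$, then $Z(\phi)$ contains $x$ once. By the Serre--Tate theorem, the number $(x\cdot(Z(\phi)-x))_\Pp$ is determined by $\phi$ and the $\OK$-linear $r$-divisible group $E[r^\infty]$ over $W$. This group is either $\mu_{r^\infty}\times\Q_r/\Z_r$ or a Lubin--Tate group, and its isomorphism class depends only on $\Pp\cap k$. So the elements $\phi\in\OK$ contribute a multiple of $\langle x,x\rangle$ and an invariant divisor.
\end{proof}

\begin{proposition}\label{vanishing}
We have $\langle x,T_mx\rangle=0$ for all $m$ prime to $M$.
\end{proposition}

\begin{proof}
Suppose first that $m<M$. For any $\phi$ in Lemma \ref{formula}, equation \eqref{degree} and Lemma \ref{endo} give $Mr\leq|D|m$, so $r<|D|$. This is impossible for an inert $r\notin S$, so the sum is empty.

The Hecke algebra of $J_0(M)$ is spanned over $\Z$ by the $T_i$ with $i\leq(M+1)/6$ \cite[Theorem 9.23]{Stein}. For general $m$, some $t=T_m-\sum_{i<M}c_iT_i$ with $c_i\in\Z$ therefore kills $J_0(M)$. It suffices to show that $\langle x,tx\rangle=0$.

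Write $t\infty=d\infty$. There is a rational function over $H$ whose divisor on $\cX$ is $tx-d\infty+Z$, with $Z$ vertical. The cusps meet neither each other nor any CM point. Pairing this divisor with $x$ and with the cusp $0$ gives
\[
\langle x,tx\rangle=\langle0,Z\rangle-\langle x,Z\rangle.
\]
Whole fibers do not contribute to the right side, so only primes $\Pp\mid M$ matter. There $Z$ is determined, up to a multiple of the fiber, by the degrees of $tx-d\infty$ on the components. Isogenies of degree prime to $M$ preserve the two ordinary components, so $tx$ meets only the component containing $x$. These degrees thus depend only on $\Pp\cap k$. Hence the right side is the class of an invariant divisor.
\end{proof}

\subsection{Isolating one prime}

\begin{proposition}\label{descent}
The primes of $R$ over any inert $\ell$ are trivial in $\Pic(R)$.
\end{proposition}

\begin{proof}
Let $\ell>|D|$, and assume the result for all smaller inert primes. Choose a prime $M>3$ with
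\[
M\ell\equiv-1\bmod D,\qquad\text{and put}\qquad m=(M\ell+1)/|D|.
\]
Then $\eta(M)=\eta(-1)\eta(\ell)=1$, so $M$ splits, and $m$ is prime to $M$.

Consider a pair $(\Pp,\phi)$ in Lemma \ref{formula}. By \eqref{degree} and Lemma \ref{endo}, we have $Mr\leq\deg\beta\leq M\ell+1$, so $r\leq\ell$. The terms with $r<\ell$ vanish by induction. If $r=\ell$, then $\deg\beta=M\ell$ and $\alpha=\pm1$. We fix the sign of $\phi$ by requiring $\alpha=1$. Since $\beta$ is not divisible by $\ell$, equation \eqref{gross} gives $n(\phi)=1$. We claim that there is exactly one such pair $(\Pp,\phi)$.

Let $\mathcal B=k\oplus k\beta_0$ be the quaternion algebra in which $\beta_0$ is conjugate-linear and $\beta_0^2=-M\ell$. Put $\phi_0=(\sqrt D)^{-1}(1+\beta_0)$. Then $\phi_0^2=-m$ and $\phi_0\delta=\bar\delta\phi_0+1$, so $\cR=\OK\oplus\OK\phi_0$ is an order. It contains $\OK\oplus\OK\beta_0$ with index $|D|$. That suborder has reduced discriminant $|D|M\ell$, so $\cR$ has reduced discriminant $M\ell$. The algebra $\mathcal B$ is definite and split at $M$, so it ramifies exactly at $\ell$ and $\infty$. Thus $\cR$ is an Eichler order of level $M$. It lies in exactly two maximal orders, and $\OK$ is optimally embedded in both.

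Fix a map $\OK\to\overline\F_\ell$. By Deuring's lifting theorem, the $h$ primes $\Pp\mid\ell$ correspond bijectively to the isomorphism classes of elliptic curves $\bar E/\overline\F_\ell$ with an optimal $\OK$-action inducing this map on the Lie algebra (see \cite[\S2]{GZ85}). Our pairs therefore correspond to the isomorphism classes of such curves with an extension of the action to $\cR$ that preserves $\bar E[\m]$. For any action of $\cR$, the ring $\End(\bar E)$ is identified with one of the two maximal orders $\cR'\supset\cR$.

For a given $\cR'$, there are two isomorphism classes of curves with an identification $\cR'\cong\End(\bar E)$. They are Frobenius twists of each other, and exactly one has the prescribed action on the Lie algebra \cite[\S3]{Ribet}. This leaves two candidates, one for each $\cR'$.

The element $\beta_0$ interchanges the two $\OK$-eigenlines of the $M$-adic Tate module, and its norm has $M$-adic valuation $1$. So it kills one of $\bar E[\m]$ and $\bar E[\bar\m]$, and maps the other isomorphically onto the one it kills. These two possibilities are the two homothety classes of $\cR$-stable lattices, and so correspond to the two orders $\cR'$. The subgroup $\bar E[\m]$ is stable under $\cR$ exactly when $\beta_0$ kills it. This proves the claim.

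Hence $\langle x,T_mx\rangle=[\Pp]$ for a single prime $\Pp\mid\ell$, and $[\Pp]=0$ by Proposition \ref{vanishing}. The other primes over $\ell$ are Galois conjugates of $\Pp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $L/H$ be the unramified abelian extension with group $\Pic(R)$. It is Galois over $\Q$. Any $\tau\in\Gal(L/\Q)\setminus\Gal(L/k)$ is a Frobenius element at some inert $\ell\notin S$. Then $\tau^2$ is the Frobenius of a prime of $H$ over $\ell$, so $\tau^2=1$ by Proposition \ref{descent}. It follows that $\Gal(L/k)$ is abelian and that $c$ acts on it by inversion.

In particular, conjugate primes of $k$ have the same inertia group in $L/k$. For each rational prime $r$, the Artin map therefore sends $(\OK\otimes\Z_r)^\times$ into the intersection of one inertia group with $\Gal(L/H)$. This intersection is trivial because $L/H$ is unramified. But these images generate $\Gal(L/H)$, by the definition of the ring class field. So $L=H$.
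\end{proof}

\begin{thebibliography}{BFHP22}

\bibitem[Bac90]{Bach} E. Bach, \emph{Explicit bounds for primality testing and related problems}, Math. Comp. \textbf{55} (1990), 355--380.

\bibitem[BFHP22]{BFHP} J.-F. Biasse, C. Fieker, T. Hofmann and A. Page, \emph{Norm relations and computational problems in number fields}, J. London Math. Soc. \textbf{105} (2022), 2373--2414.

\bibitem[BS16]{BS} J.-F. Biasse and F. Song, \emph{Efficient quantum algorithms for computing class groups and solving the principal ideal problem in arbitrary degree number fields}, Proc. SODA 2016, 893--902.

\bibitem[BPW25]{BPW} K. de Boer, A. Pellet-Mary and B. Wesolowski, \emph{Rigorous methods for computational number theory}, arXiv:2512.01588.

\bibitem[BL94]{BL} J. Buchmann and H. W. Lenstra, Jr., \emph{Approximating rings of integers of number fields}, J. Th\'eor. Nombres Bordeaux \textbf{6} (1994), 221--260.

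\bibitem[CG18]{CG} F. Calegari and D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. \textbf{211} (2018), 297--433.

\bibitem[CS19]{CS} F. Calegari and J. Specter, \emph{Pseudorepresentations of weight one are unramified}, Algebra Number Theory \textbf{13} (2019), 1583--1596.

\bibitem[DLR17]{DLR} H. Darmon, A. Lauder and V. Rotger, \emph{First order $p$-adic deformations of weight one newforms}, in: $L$-functions and automorphic forms, Springer, 2017.

\bibitem[EHKS14]{EHKS} K. Eisentr\"ager, S. Hallgren, A. Kitaev and F. Song, \emph{A quantum algorithm for computing the unit group of an arbitrary degree number field}, Proc. STOC 2014, 293--302.

\bibitem[Fri89]{Friedman} E. Friedman, \emph{Analytic formulas for the regulator of a number field}, Invent. Math. \textbf{98} (1989), 599--622.

\bibitem[Gro86]{Gross} B. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. \textbf{84} (1986), 321--326.

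\bibitem[GZ85]{GZ85} B. Gross and D. Zagier, \emph{On singular moduli}, J. Reine Angew. Math. \textbf{355} (1985), 191--220.

\bibitem[GZ86]{GZ86} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986), 225--320.

\bibitem[Kat73]{Katz} N. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. \textbf{350}, Springer, 1973, 69--190.

\bibitem[Kuc12]{Kuc} \"O. K\"u\c{c}\"uksakall\i, \emph{Class numbers of ring class fields of prime conductor}, Acta Arith. \textbf{153} (2012).

\bibitem[LO77]{LO} J. Lagarias and A. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in: Algebraic number fields, Academic Press, 1977, 409--464.

\bibitem[LW22]{LW} J. Lang and P. Wake, \emph{A modular construction of unramified $p$-extensions of $\Q(N^{1/p})$}, Proc. Amer. Math. Soc. Ser. B \textbf{9} (2022), 415--431.

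\bibitem[Lan87]{Lang} S. Lang, \emph{Elliptic functions}, second edition, Springer, 1987.

\bibitem[Len92]{Lenstra} H. W. Lenstra, Jr., \emph{Algorithms in algebraic number theory}, Bull. Amer. Math. Soc. \textbf{26} (1992), 211--244.

\bibitem[OV11]{OV} H. Oukhaba and S. Vigui\'e, \emph{On Gras conjecture for imaginary quadratic fields}, arXiv:1102.0903.

\bibitem[Rib89]{Ribet} K. Ribet, \emph{Bimodules and abelian surfaces}, Adv. Stud. Pure Math. \textbf{17} (1989), 359--407.

\bibitem[Rub91]{Rubin} K. Rubin, \emph{The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields}, Invent. Math. \textbf{103} (1991), 25--68.

\bibitem[Sch03]{Schoof} R. Schoof, \emph{Class numbers of real cyclotomic fields of prime conductor}, Math. Comp. \textbf{72} (2003), 913--937.

\bibitem[Sta74]{Stark} H. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. \textbf{23} (1974), 135--152.

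\bibitem[Ste07]{Stein} W. Stein, \emph{Modular forms, a computational approach}, Amer. Math. Soc., 2007.

\end{thebibliography}
\end{document}
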